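\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bfx}{\mathbf x}
\newcommand{\bfb}{\boldsymbol\beta}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Escaping sets of arbitrary class $\cB$ functions]{The Hausdorff dimension of the escaping set of an arbitrary function of class $\cB$}
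\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff dimension of the escaping set of every transcendental entire or meromorphic function of class $\cB$. It equals the eventual dimension, and it is the critical exponent of a linear inequality that involves no iteration. This removes both hypotheses from a theorem of Mayer and Urba\'nski. If infinity is not an asymptotic value and the poles $a_j$ have multiplicities at most $(\log|a_j|)^{1+o(1)}$, the dimension is the critical exponent of an explicit series, and this range of multiplicities is sharp. We also find quasiconformally equivalent entire functions whose escaping sets have different dimensions. These results answer two questions of Rempe and Stallard. Outside class $\cB$, equality with the eventual dimension can fail.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let $\cB$ be the Eremenko--Lyubich class \cite{EL} of transcendental meromorphic functions $f:\C\to\widehat\C$ whose set $S(f)$ of finite critical and asymptotic values is bounded. Entire functions are included. Our subject is the Hausdorff dimension $\HD$ of the \emph{escaping set} $\cI(f)$ and of the larger sets $\cI_R(f)$, where
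$$
\cI(f)=\{z: f^n(z)\to\infty\},\qquad
\cI_R(f)=\{z:\liminf_{n\to\infty}|f^n(z)|\ge R\}.
$$
Only points whose orbits avoid the poles are considered.

For exponential maps $\HD(\cI(f))=2$, by McMullen \cite{Mc}. The same holds for all entire $f\in\cB$ of finite order, by Bara\'nski \cite{Ba} and Schubert \cite{Sch}. In infinite order there are lower bounds in terms of growth \cite{BKS}. Every value in $[1,2]$ occurs for entire functions \cite{RS}, even with finitely many singular values, as Fu and Su \cite{FS} recently showed. For meromorphic functions every value in $[0,2]$ occurs \cite{BK,AC,BC}. See \cite{BR} for a survey.

An exact formula is known for the subclass studied by Bergweiler and Kotus \cite{BK}. List the nonzero poles $a_j$ of $f$ by increasing modulus, and write
$$
f(z)\sim\Big(\frac{b_j}{z-a_j}\Big)^{m_j}\quad\text{as } z\to a_j,
\qquad M=\limsup_{j\to\infty}m_j .
$$

\begin{thm}[Mayer and Urba\'nski \cite{MU}]\label{MU}
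Suppose that $f\in\cB$, that $\infty$ is not an asymptotic value of $f$, and that $M<\infty$. Then $\HD(\cI(f))=\lim_{R\to\infty}\HD(\cI_R(f))=\delta$, where $\delta$ is the critical exponent of
\begin{equation}\label{MUseries}
\sum_j\Big(\frac{|b_j|}{|a_j|^{1+1/M}}\Big)^t .
\end{equation}
\end{thm}

For unbounded multiplicities \cite{MU} gives a lower bound, and for entire functions the series is empty. We introduce an exponent that makes sense for all of $\cB$.

Give $\C^*=\C\setminus\{0\}$ the cylindrical metric $|dz|/|z|$, with distance $d$, balls $B(z,r)$ and area $\sigma$. The derivative of $f$ in this metric is $\|f'(z)\|=|zf'(z)/f(z)|$. Put
$$
\Om_R=\{z:|z|>R,\ R<|f(z)|<\infty\},\qquad A(w)=\{z:|w|/e<|z|<e|w|\}.
$$
For a Borel function $u:\C^*\to[0,\infty)$ and $0<t<2$ put
$$
\|u\|_t=\sup_{z\in\C^*,\ 0<r\le1}\frac1{r^t}\int_{B(z,r)}u\,d\sigma,\qquad
\bar u(w)=\int_{A(w)}u\,d\sigma,
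$$
$$
\cK_tu(z)=\|f'(z)\|^{2-t}\,\bar u(f(z)).
$$

\begin{dfn}
A \emph{$t$-subsolution on $\Om_R$} is a Borel function $u\ge0$ that vanishes off $\Om_R$ and satisfies
$$
0<\|u\|_t<\infty\qquad\text{and}\qquad u\le\cK_tu\ \text{ on }\Om_R .
$$
The \emph{critical exponent} $\Delta(f)$ is the supremum of the $t\in(0,2)$ for which there is a $t$-subsolution on $\Om_R$ for every $R$. If there is no such $t$, then $\Delta(f)=0$.
\end{dfn}

Here is our main result.

\begin{thm}\label{main}
For every $f\in\cB$,
$$
\HD(\cI(f))=\lim_{R\to\infty}\HD(\cI_R(f))=\Delta(f).
$$
\end{thm}

Rempe and Stallard \cite{RS} asked whether the \emph{eventual dimension} of an entire $f\in\cB$ can differ from $\HD(\cI(f))$. It lies between the first two numbers above, so it cannot.

The definition of $\Delta(f)$ uses only $|f|$ and $|f'|$, and subsolutions can often be written down. For $f(z)=e^z$, let $u$ be the indicator function of $\{|z|>R,\ |\arg z|<\pi/4\}$ with $R$ large. On this set $\cK_tu=\pi|z|^{2-t}\ge u$, which gives McMullen's value $2$.

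Next we evaluate $\Delta(f)$ by a series. If $f$ has infinitely many poles, put
$$
W_t(j_1,\dots,j_n)=\prod_{i=1}^n m_{j_i}
\bigg(\frac{|b_{j_i}|}{m_{j_i}\,|a_{j_i}|^{1+1/m_{j_{i-1}}}}\bigg)^t,\qquad m_{j_0}:=1,
$$
$$
Z_N(t)=\sum_{n\ge1}\ \sum_{j_1,\dots,j_n\ge N}W_t(j_1,\dots,j_n),\qquad
\delta^*=\inf\{t>0: Z_N(t)<\infty\text{ for some }N\}.
$$
Thus the multiplicity of the preceding pole takes over the role of $M$ in \eqref{MUseries}.

\begin{thm}\label{series}
Let $f\in\cB$ have infinitely many poles. Then $\HD(\cI(f))\ge\delta^*$. Equality holds if $\infty$ is not an asymptotic value and
\begin{equation}\label{growth}
\limsup_{j\to\infty}\frac{\log m_j}{\log\log|a_j|}\le1 .
\end{equation}
\end{thm}

If $M<\infty$ then $\delta^*=\delta$ (Corollary \ref{single}), so Theorem \ref{MU} is a special case. If the constant $1$ in \eqref{growth} is increased, then no formula in terms of $a_j$, $b_j$ and $m_j$ exists.

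\begin{thm}\label{sharp}
Let $0<\gamma<1/2$. There are $f_0,f_1\in\cB$, neither having $\infty$ as an asymptotic value, with the same $a_j$, $b_j$ and $m_j$, such that $m_j\asymp(\log|a_j|)^{1+2\gamma}$ and
$$
\HD(\cI(f_0))=\frac2{1+\gamma},\qquad \HD(\cI(f_1))=2 .
$$
\end{thm}

Functions $F$ and $g$ are \emph{quasiconformally equivalent} if $\psi\circ F=g\circ\varphi$ for some quasiconformal homeomorphisms $\varphi,\psi$ of $\C$. A second question in \cite{RS}, also raised in \cite{BKS}, is whether this relation preserves the dimension of the escaping set of entire functions in $\cB$. Aspenberg and Cui \cite{AC} gave counterexamples with poles. DeZotti and Rempe-Gillen \cite{DR} showed that a related quantity, the eventual hyperbolic dimension, is not preserved. Theorem \ref{main} gives a negative answer to the original question.

\begin{thm}\label{qc}
Let $F\in\cB$ be the entire function with $\HD(\cI(F))=1$ from \cite{RS}. For every $\theta<2$ there is an entire $g\in\cB$, quasiconformally equivalent to $F$, with $\HD(\cI(g))\ge\theta$.
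\end{thm}

Finally, the one hypothesis left in Theorem \ref{main} cannot be dropped, even if only points of the Julia set $\mathcal J(f)$ are counted.

\begin{thm}\label{notB}
There is a transcendental meromorphic $f$ such that $\HD(\cI(f))<2$, while $\cI_R(f)\cap\mathcal J(f)$ has positive area for every $R$.
\end{thm}

Section \ref{s2} collects standard facts. In Section \ref{s3} we obtain the upper bound by smoothing Frostman measures into a subsolution. For the lower bound, a subsolution serves as the transition density of a random pseudo-orbit. In Section \ref{s4} we estimate the distribution of the true orbit that shadows it, and in Section \ref{s5} we make these orbits escape. To do so we wait in each region long enough to pay for the passage to the next one. This idea was used for iterated function systems by Bergweiler and Peter \cite{BP} and by Rempe-Gillen and Urba\'nski \cite{RU}; compare \cite{MU}. Theorem \ref{series} is proved in Section \ref{s6}, and the last three theorems in Section \ref{s7}.

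\section{Preliminaries}\label{s2}

Euclidean disks are written $\D(a,r)$, and $\D=\D(0,1)$. Diameters and Lipschitz constants refer to $d$, except in Subsection \ref{s73}. The letters $c,C$ denote positive constants that may change from line to line, and $A\asymp B$ means $cA\le B\le CA$. We abbreviate
$$
\ell(z)=1/\|f'(z)\| .
$$

Let $f\in\cB$. Fix $R_0\ge1$ such that $S(f)\subset\D(0,R_0/2)$, and such that $|f(0)|<R_0$ unless $0$ is a pole. Every component of $\{|f|>R_0\}$, poles included, is simply connected and is of one of two kinds (\cite[Section 2]{EL}, \cite[Lemma 2.1]{RiS}).
\begin{itemize}
\item It is a \emph{tract}, on which $f$ is a universal covering of $\{R_0<|w|<\infty\}$. In this case $\infty$ is an asymptotic value.
\item It is bounded and contains exactly one pole.
\end{itemize}
A component containing $0$ is therefore bounded. We discard it, together with its pole. For the component $U_j$ containing $a_j$ there is a conformal map $\phi_j:\D\to U_j$ with
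\begin{equation}\label{phi}
f(\phi_j(\zeta))=R_0\zeta^{-m_j},\qquad |\phi_j'(0)|=|b_j|R_0^{-1/m_j},\qquad
\ell(\phi_j(\zeta))=\frac{|\zeta\phi_j'(\zeta)|}{m_j|\phi_j(\zeta)|}.
\end{equation}
Since $\phi_j$ omits $0$, Koebe's one-quarter theorem gives
\begin{equation}\label{quarter}
|\phi_j'(\zeta)/\phi_j(\zeta)|\le 4/(1-|\zeta|^2).
\end{equation}

Let $X_R$ be the Borel set of points whose whole orbit lies in $\Om_R$. Then $f(X_R)\subset X_R$ and $\cI_{2R}(f)\subset\bigcup_nf^{-n}(X_R)$. Hence
\begin{equation}\label{XR}
\HD(\cI(f))\le\lim_{S\to\infty}\HD(\cI_S(f))\le\HD(X_R)\quad\text{for every }R .
\end{equation}

If $\|u\|_t<\infty$, then $\bar u$ is continuous, depends only on $|w|$, and is at most $C\|u\|_t$ with $C$ absolute. Also $\|u\|_s\le\|u\|_t$ for $s\le t$. By Fubini's theorem, for $0\le\kappa\le2$,
\begin{equation}\label{fubini}
4\pi\int u\,|z|^{-\kappa}d\sigma\le\int\bar u\,|w|^{-\kappa}d\sigma\le4\pi e^2\int u\,|z|^{-\kappa}d\sigma .
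\end{equation}
The Jacobian of $f$ with respect to $\sigma$ is $\|f'\|^2$. So for Borel $E\subset\Om_{R_0}$ and $h\ge0$,
\begin{equation}\label{change}
\int_E h\,\cK_tu\,d\sigma=\int\bar u(w)\sum_{z\in E,\ f(z)=w}\ell(z)^th(z)\,d\sigma(w).
\end{equation}

The Hausdorff content $\cH^s_\infty(E)$ is the infimum of $\sum(\diam E_i)^s$ over all countable covers of $E$. We use Frostman's lemma \cite[Theorem 8.8]{Ma} in the following form. A Borel subset $E$ of an annulus $A(w)$ carries a measure of mass at least $c\,\cH^s_\infty(E)$ that gives every Borel set $E'$ mass at most $\cH^s_\infty(E')$. Here $c$ is absolute. (Cut the annulus into eight sectors isometric to rectangles, and use the one in which $E$ has the largest content.)

\section{Estimates and upper bound}\label{s3}

\subsection{Inverse branches}
The expansion estimate of Eremenko and Lyubich holds near poles too, with a constant independent of the multiplicity. Put $\lambda_R=2/\log(R/R_0)$.

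\begin{lem}\label{branch}
There are $K\ge1$ and $R_1>R_0$ with $K\lambda_{R_1}\le1/2$ such that the following holds for $R\ge R_1$ and $z\in\Om_R$.
\begin{enumerate}
\item $\ell(z)\le\lambda_R$.
\item There is a holomorphic $G_z:\D(0,10)\to\C^*$ with $G_z(0)=z$ and $f(G_z(\omega))=f(z)e^\omega$. It satisfies $G_z(\D(0,1/4))\supset B(z,\ell(z)/16)$ and
$$
\ell(z)/K\le|G_z'(\omega)/G_z(\omega)|=\ell(G_z(\omega))\le K\ell(z)\quad\text{for }|\omega|\le5 .
$$
\item The set $P_z=G_z(\{|\omega|\le5\})$ lies in $B(z,K\ell(z))$, and $f$ is $K/\ell(z)$-Lipschitz on $P_z$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $R_1>e^{10}R_0$ so large that the discarded component, if there is one, lies in $\D(0,R_1)$. Put $L=\log(|f(z)|/R_0)$. By the covering property $G_z$ exists on the half-plane $\Re\omega>-L$. If $z$ lies in a tract, then $G_z$ is univalent and omits $0$, so the one-quarter theorem gives $\ell(z)\le2/L$. If $z=\phi_j(\zeta)$, then $|\zeta|=e^{-L/m_j}$, and \eqref{phi} and \eqref{quarter} give
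$$
\ell(z)\le\frac{2}{m_j\sinh(L/m_j)}\le\frac2L .
$$
This proves (1).

The exponential is injective on disks of radius $3$, hence so is $\log G_z$. Koebe's theorems now give (2) and the inclusion in (3), with an absolute constant. They also give $G_z(\D(\omega,r))\supset B(y,r\ell(y)/4)$ for $y=G_z(\omega)$, $|\omega|\le5$ and $r\le3$. So for $y,y'\in P_z$ with $d(y,y')<3\ell(y)/4$ we have $d(f(y),f(y'))\le4d(y,y')/\ell(y)$. For all other pairs in $P_z$ we have $d(f(y),f(y'))\le10\le14d(y,y')/\ell(y)$. This proves (3). Finally, enlarge $R_1$ so that $K\lambda_{R_1}\le1/2$.
\end{proof}

\subsection{Upper estimate}

\begin{prop}\label{upper}
For every $f\in\cB$ we have $\lim_{R\to\infty}\HD(\cI_R(f))\le\Delta(f)$.
\end{prop}

\begin{proof}
Let $0<t<s<\lim_R\HD(\cI_R(f))$, so that $s<2$. Let $R\ge2R_1$ and $X=X_R$. The constants below do not depend on $R$. Put
$$
A_k=\{k/4\le\log|z|<(k+1)/4\},\qquad h_k=\cH^s_\infty(X\cap A_k)\le C .
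$$
By \eqref{XR}, some $h_k$ is positive. Let $\nu_k$ be a Frostman measure on $X\cap A_k$ of mass at least $ch_k$, and let $\nu=\sum\nu_k$. Then
\begin{equation}\label{nu}
\nu(E)\le C\,\cH^s_\infty(E\cap X)\quad\text{if }\diam E\le4 .
\end{equation}
We spread the mass at $y$ evenly over the ball $B_y=B(y,\ell(y)/16)$:
$$
u(z)=\int\frac{\mathbf 1_{B_y}(z)}{\sigma(B_y)}\,d\nu(y).
$$
Clearly $\int u\,d\sigma>0$.

Suppose that $z\in B_y$ with $y\in X$. Then $z=G_y(\omega)$ with $|\omega|<1/4$. Hence $z\in\Om_{R/2}$, $\ell(z)\asymp\ell(y)$ and $y=G_z(-\omega)$. So $u$ vanishes off $\Om_{R/2}$, and for $z\in\Om_{R/2}$,
$$
u(z)\le C\ell(z)^{-2}\,\nu\big(G_z(\D(0,1/4))\big).
$$
Since $f(X)\subset X$, the set $X\cap G_z(\D(0,1/4))$ lies in the image of $X\cap B(f(z),1/4)$ under a $K\ell(z)$-Lipschitz map. By \eqref{nu},
\begin{equation}\label{point}
u(z)\le C\ell(z)^{s-2}\sum_{k:\,A_k\cap B(f(z),1/4)\ne\emptyset}h_k .
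\end{equation}
For the indices $k$ in this sum and $y\in X\cap A_k$ we have $B_y\subset A(f(z))$. The sum is therefore at most $C\bar u(f(z))$. Thus $u\le C\lambda_{R/2}^{s-t}\,\cK_tu\le\cK_tu$ on $\Om_{R/2}$ when $R$ is large.

It remains to bound the integral of $u$ over a ball $B(x,r)$ with $r\le1$. Where $\ell(z)>r$, we have $u(z)\le Cr^{s-2}$ by \eqref{point}, so these points contribute at most $Cr^s$. The points with $\ell(z)\le r$ receive mass only from $y\in B(x,\min\{Cr,2\})$. By \eqref{nu} they also contribute at most $Cr^s$. Hence $\|u\|_t\le\|u\|_s<\infty$, and $u$ is a $t$-subsolution on $\Om_{R/2}$. It follows that $\Delta(f)\ge t$.
\end{proof}

\section{Random pseudo-orbits}\label{s4}

We need to let the function $u$ change along an orbit. A \emph{$t$-system on $\Om_R$} consists of two things. The first is a countable family $(u_\alpha)$ of nonnegative Borel functions that vanish off $\Om_R$ and satisfy $\|u_\alpha\|_t\le1$. The second is a Borel rule that assigns to each pair $(\alpha,z)$ with $u_\alpha(z)>0$ a \emph{successor} $\tau(\alpha,z)$ such that
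\begin{equation}\label{system}
u_\alpha(z)\le\cK_tu_{\tau(\alpha,z)}(z).
\end{equation}
A \emph{path} is a sequence $(\alpha_n,z_n)_{n\ge0}$ with
$$
u_{\alpha_n}(z_n)>0,\qquad\alpha_{n+1}=\tau(\alpha_n,z_n),\qquad z_{n+1}\in A(f(z_n)).
$$

\begin{prop}\label{random}
For $0<s<t<2$ there is $R_2\ge R_1$ with the following property. Suppose that there is a $t$-system on $\Om_{R_2}$ in which some $\|u_\alpha\|_t$ is positive and $z_n\to\infty$ along every path. Then $\HD(\cI(f))\ge s$.
\end{prop}

\begin{proof}
Given a path, let $\omega_n$ be the principal logarithm of $z_{n+1}/f(z_n)$, so that $|\omega_n|<4$. The formula
$$
g_n(z_{n+1}e^\omega)=G_{z_n}(\omega_n+\omega),\qquad|\omega|\le1,
$$
defines a branch of $f^{-1}$ on $\overline B(z_{n+1},1)$. By Lemma \ref{branch} it is $1/2$-Lipschitz and takes values in $P_{z_n}\subset B(z_n,1)$. So
$$
Y=\lim_{n\to\infty}g_0\circ\dots\circ g_n(z_{n+1})\in P_{z_0}
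$$
exists and is a Borel function of the path. The point attached to the shifted path is $f(Y)$. Hence $d(f^n(Y),z_n)\le1$ for all $n$, and $Y\in\cI(f)$.

For an index $\alpha$ and $w\in\C^*$ we define a finite measure on the paths with $\alpha_0=\alpha$. Distribute $z_0$ according to $u_\alpha\sigma|_{A(w)}$, without normalizing. Given the past, choose $z_{n+1}$ according to the probability measure proportional to $u_{\alpha_{n+1}}\sigma|_{A(f(z_n))}$. This is possible by \eqref{system}. Let $\nu_{\alpha,w}$ be the resulting distribution of $Y$. It is carried by $\cI(f)$ and has mass $\bar u_\alpha(w)\le C$. Conditionally on $z_0=z$, the law of $f(Y)$ is
\begin{equation}\label{markov}
\nu_{\beta,f(z)}/\bar u_\beta(f(z)),\qquad\text{where }\beta=\tau(\alpha,z).
\end{equation}

Fix $\eps>0$. Let $\mathcal N$ be the supremum of $r^{-s}\nu_{\alpha,w}(B(x,r))$ over all $\alpha,w,x$ and all $r\ge\eps$. It is finite because the masses are bounded. We show that it is bounded independently of $\eps$.

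Let $B=B(x,r)$ with $r\ge\eps$. If $Y\in B$, then $d(z_0,x)<r+K\ell(z_0)$. So the paths with $\ell(z_0)\le r$ contribute to $\nu_{\alpha,w}(B)$ at most
$$
\int_{A(w)\cap B(x,2Kr)}u_\alpha\,d\sigma\le C\min\{1,r^t\}\le Cr^s .
$$
The other paths with $Y\in B$ start in the set
$$
E=\{z: u_\alpha(z)>0,\ d(z,x)<2K\ell(z)\}\subset B(x,2K\lambda_{R_2}).
$$
If $z_0=z$ and $Y\in B$, then $f(Y)\in f(B\cap P_z)$. By Lemma \ref{branch}(3) this set lies in a ball of radius $3Kr/\ell(z)\ge\eps$. By \eqref{markov} and \eqref{system}, these paths contribute at most
\begin{align*}
\int_E\frac{u_\alpha(z)}{\bar u_{\tau(\alpha,z)}(f(z))}\,\mathcal N\Big(\frac{3Kr}{\ell(z)}\Big)^sd\sigma(z)
&\le C\mathcal Nr^s\int_E\ell(z)^{t-s-2}\,d\sigma(z)\\
&\le C\mathcal Nr^s\int_Ed(z,x)^{t-s-2}\,d\sigma(z)
\le C\lambda_{R_2}^{t-s}\,\mathcal Nr^s .
\end{align*}
The constants depend only on $K$, $s$ and $t$. For large $R_2$ we obtain $\mathcal N\le C+\mathcal N/2$, so $\mathcal N\le2C$. Letting $\eps\to0$ gives $\nu_{\alpha,w}(B(x,r))\le2Cr^s$ for all balls. Some $\nu_{\alpha,w}$ is nonzero, and the mass distribution principle finishes the proof.
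\end{proof}

\section{Lower bound}\label{s5}

\subsection{Connecting distant regions}
The paths of a single subsolution need not escape. The next lemma allows us to pass from one subsolution to another while staying near infinity.

\begin{lem}\label{connect}
Let $0<t<2$ and $S\ge R_1$. For all sufficiently large $S'>S$ the following holds. Let $v_0\ge0$ vanish off $\Om_{S'}$, with $0<\|v_0\|_t\le1$. Define inductively
$$
v_{p+1}=\min\{1/\pi,\ \cK_tv_p\}\ \text{ on }\Om_S,\qquad v_{p+1}=0\ \text{ elsewhere}.
$$
Then $\|v_p\|_t\le1$ for all $p$. If $A(w)$ meets $\Om_{S'}$, then $\bar v_p(w)>0$ for some $p$.
\end{lem}

\begin{proof}
The first assertion is clear. Write $w\to w'$ if $|f(z)|=|w'|$ for some $z\in A(w)\cap\Om_S$. Since $\bar v_p$ is radial and continuous, $w\to w'$ and $\bar v_p(w')>0$ imply $\bar v_{p+1}(w)>0$. There is $w_*$ with $|w_*|>S'$ and $\bar v_0(w_*)>0$. So it suffices to join $w$ to $w_*$ by finitely many arrows.

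Let $|w|\ge eS$. We cannot have $|f|>R_0$ throughout $A(w)$, because a simply connected domain containing $A(w)$ contains $0$. As $A(w)$ is connected, it follows that
$$
w\to w'\quad\text{whenever}\quad |w|\ge eS\ \text{ and }\ S<|w'|<\sup_{A(w)}|f| .
$$
Now let $A(w)$ meet $\Om_{S'}$, so that $|w|>S'/e$ and $\sup_{A(w)}|f|>S'$. If $f$ has a pole $a$ with $|a|>eS$, take $S'\ge e|a|$. Then $w\to a\to w_*$. Otherwise $\infty$ is an isolated essential singularity, and $\sup_{A(w')}|f|>2|w'|$ for all large $|w'|$. For large $S'$ we then have $w\to2w\to\dots\to2^kw\to w_*$ with a suitable $k$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
In view of \eqref{XR} and Proposition \ref{upper}, it remains to prove the following.

\begin{prop}
For every $f\in\cB$ we have $\HD(\cI(f))\ge\Delta(f)$.
\end{prop}

\begin{proof}
Let $0<s<t<\Delta(f)$. Choose $t'>t$ such that there are $t'$-subsolutions on every $\Om_R$. Let $S_i\nearrow\infty$, with $S_1\ge R_2$ and $\lambda_{S_1}^{t'-t}\le1/2$. Let $S_i'$ be an increasing sequence such that Lemma \ref{connect} applies to each pair $S_i,S_i'$. Let $u_i$ be a $t'$-subsolution on $\Om_{2S_i'}$, scaled so that $\|u_i\|_t=1$. Since $\cK_{t'}=\ell^{t'-t}\cK_t$, we have
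\begin{equation}\label{gain}
u_i\le\tfrac12\cK_tu_i\quad\text{on }\Om_{2S_i'} .
\end{equation}
Let $v_{i,p}$ be the functions given by Lemma \ref{connect} for $S=S_i$ and $v_{i,0}=u_{i+1}$.

Our system consists of the functions $u_{i,k}=2^{-k}u_i$ for $k\ge0$ and $v_{i,p}$ for $p\ge1$. We identify $v_{i,0}$ with $u_{i+1,0}$. Successors are defined as follows.
\begin{itemize}
\item The successor of $v_{i,p}$ is $v_{i,p-1}$.
\item The successor of $u_{i,k}$ at $z$ is $v_{i,p}$, where $p\ge0$ is least with
\begin{equation}\label{switch}
\bar v_{i,p}(f(z))\ge2^{-k}\bar u_i(f(z)).
\end{equation}
If there is no such $p$, the successor is $u_{i,k+1}$.
\end{itemize}
Condition \eqref{system} holds by \eqref{gain} and the definition of $v_{i,p}$.

Consider a path. If the index $i$ tends to infinity along it, then $z_n\to\infty$, because $u_{i,k}$ and $v_{i,p}$ vanish off $\Om_{S_i}$. Otherwise the path eventually runs through $u_{i,k},u_{i,k+1},\dots$ with $i$ fixed. Suppose that in this case $z_n\not\to\infty$. Then along a subsequence $z_{n+1}\to z_*$ and $f(z_n)\to w$, with $z_*,w\in\C^*$. The point $z_*$ lies in the closures of $A(w)$ and of $\Om_{2S_i'}$, so $A(w)$ meets $\Om_{S_i'}$. By Lemma \ref{connect}, $\bar v_{i,p}(w)>0$ for some $p$. Since $\bar v_{i,p}$ is continuous, $\bar u_i$ is bounded and $k\to\infty$, condition \eqref{switch} holds at $z_n$ for all large $n$ in the subsequence. This contradicts the successor rule.

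So every path tends to infinity, and Proposition \ref{random} gives $\HD(\cI(f))\ge s$.
\end{proof}

\section{Functions with infinitely many poles}\label{s6}

We now prove Theorem \ref{series}. Put $x_j=\log|a_j|$ and $\beta_j=|b_j|/|a_j|$. We only consider $j$ with $x_j\ge1$. By \eqref{phi} and \eqref{quarter}, $\beta_j\le4R_0$. When a word $(j_1,\dots,j_n)$ is given, we write $\bfa_i,\bfm_i,\bfx_i,\bfb_i$ for $a_{j_i},m_{j_i},x_{j_i},\beta_{j_i}$, and put
\begin{equation}\label{q}
q_i=\frac{\bfb_i}{\bfm_i}\,e^{-\bfx_{i+1}/\bfm_i}\le\frac{4R_0}{\bfx_{i+1}},\qquad Q=q_1\cdots q_{n-1}.
\end{equation}
In this notation
\begin{equation}\label{W}
W_t(j_1,\dots,j_n)=\bfm_1\cdots\bfm_n\,\big(e^{-\bfx_1}Q\,\bfb_n/\bfm_n\big)^t .
\end{equation}

\subsection{The inequality $\HD(\cI(f))\ge\delta^*$}
We first check that $\delta^*\le2$. The disks $\D(a_j,|b_j|/(4R_0))\subset U_j$ are disjoint, so comparing areas gives $\sum_{k\le x_j<k+1}\beta_j^2\le C$. Hence $m^{-1}\sum_j\beta_j^2e^{-2x_j/m}\le C$ for all $m\ge1$. Summing over $j_n,\dots,j_1$ in turn, we find that the words of length $n$ contribute at most $C^n$ to $Z_N(2)$. By \eqref{q} and \eqref{W}, $Z_N(t)$ is then finite for each $t>2$ once $N$ is large.

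Let $0<t<\delta^*$ and $R\ge R_1$. By Theorem \ref{main} it suffices to find a $t$-subsolution on $\Om_R$. The compact set $\{|z|\le2eR,\ |f(z)|\ge2R\}$ meets only finitely many components of $\{|f|>R_0\}$. Choose $N$ such that it misses $U_j$ for all $j\ge N$.

For a set $J$ of indices, let $Z_{J,n}$ be the sum of $W_t$ over $J^n$. Since $Z_N(t)=\infty$, there are $n_0$ and a finite $J\subset[N,\infty)$ with $Z_{J,n_0}>2^{-n_0}$. As $W_t$ is supermultiplicative under concatenation, $Z_{J,n}>2^{-n}$ for all multiples $n$ of $n_0$.

Choose $R'>2R$ with $\bigcup_{j\in J}U_j\subset\D(0,R'/e)$, and put
$$
E=\bigcup_{j\in J}\{z\in U_j:2R\le|f(z)|\le R'\}\subset\Om_R .
$$
Extend functions $u\in C(E)$ by zero and define $Tu=(\cK_tu)|_E$. The operator $T$ is positive, and it is compact by the Arzel\`a--Ascoli theorem. Note that $\bar u$ vanishes off $\{2R\le|w|\le R'\}$.

Let $\Lambda_m(u)=\int u\,|z|^{-t/m}d\sigma$. The function $|\phi_j'|^t|\phi_j|^{-t-t/m}$ is subharmonic in $\D$. So by \eqref{phi}, for $r>R_0$ the mean over $|w|=r$ of
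$$
\sum_{z\in U_j,\ f(z)=w}\ell(z)^t|z|^{-t/m}
\qquad\text{is at least}\qquad
m_j\Big(\frac{|b_j|}{m_j|a_j|^{1+1/m}}\Big)^tr^{-t/m_j}.
$$
Since $\bar u$ is radial, \eqref{change} and \eqref{fubini} give, for $u\ge0$,
$$
\Lambda_m(Tu)\ge4\pi\sum_{j\in J}m_j\Big(\frac{|b_j|}{m_j|a_j|^{1+1/m}}\Big)^t\Lambda_{m_j}(u).
$$
Iterating, and using $\Lambda_m\ge\Lambda_1$, we get $\Lambda_1(T^n\mathbf 1_E)\ge(4\pi)^nZ_{J,n}\Lambda_1(\mathbf 1_E)$. So the spectral radius of $T$ is at least $2\pi$. By the Krein--Rutman theorem it is an eigenvalue with a nonnegative eigenfunction. This eigenfunction is a $t$-subsolution on $\Om_R$. \qed

\subsection{The opposite inequality}
Assume that $\infty$ is not an asymptotic value and that \eqref{growth} holds. As in \cite{BK}, we cover $X_R$ by pullbacks of neighborhoods of poles. Here the distortion of the maps $\phi_j$ is unbounded on the relevant sets, and we control it by a telescoping product.

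We may assume that $\delta^*<2$. Let $0<s<t<2$ and $Z_N(s)<\infty$. By \eqref{XR} it suffices to prove $\HD(X_R)\le t$ for large $R$. Put $\eps=(t-s)/29$. There are no tracts, and each $U_j$ is bounded. So $\Om_R$ is covered by the sets $U_j$ with $j\ge N(R)$, where $N(R)\to\infty$. For large $R$ these indices satisfy $j\ge N$, $m_j^{1-\eps}\le x_j$ and $m_j\le x_j^2$. The constants below do not depend on $R$.

Let $z\in X_R$. Write $z_i=f^{i-1}(z)=\phi_{j_i}(\zeta_i)$ and $D_i=1/(1-|\zeta_i|)$. By \eqref{phi} and the inequality $1/(1-e^{-y})\le1+1/y$,
\begin{equation}\label{D}
1\le D_i\le1+\frac{\bfm_i}{\log(|z_{i+1}|/R_0)}\le2\bfm_i .
\end{equation}
Apply Koebe's growth and distortion theorems to the univalent map $\log\phi_{j_i}$, and also integrate \eqref{quarter}. This gives
\begin{gather}
d(z_i,\bfa_i)\le\min\{\bfb_iD_i^2,\ 2\log(2D_i)\},\label{pos}\\
\ell(z_i)\le2D_i^3\,\frac{\bfb_i}{\bfm_i}\,|z_{i+1}|^{-1/\bfm_i}\le8D_i^3D_{i+1}^2\,q_i .\label{der}
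\end{gather}
Since $D_i\le2\bfx_i^2$, \eqref{pos} shows that $\log(|z_i|/R_0)\ge\bfx_i/2$ for large $R$. With $y=\bfx_{i+1}/\bfm_i$, \eqref{D} now yields
$$
D_i\le2(1+y)\frac{\bfm_i}{\bfx_{i+1}}\le C(\bfm_ie^y)^\eps\frac{\bfx_i}{\bfx_{i+1}}\le C_0\,q_i^{-\eps}\frac{\bfx_i}{\bfx_{i+1}} .
$$
Multiplying these inequalities gives
$$
\bfx_nD_1\cdots D_{n-1}\le\Theta:=C_0^{n-1}\bfx_1Q^{-\eps}.
$$
In particular $\bfm_n\le\Theta^2$ and $D_n\le2\Theta^2$. So \eqref{der} gives
\begin{equation}\label{prod}
\ell(z_1)\cdots\ell(z_{n-1})\le8^n\Theta^9Q .
\end{equation}

Now fix a word $(j_1,\dots,j_n)$ that occurs as an itinerary in $X_R$. By \eqref{pos} the possible points $z_n$ lie within distance $4\bfb_n\Theta^4$ of $\bfa_n$. Cover them by at most $C\Theta^8$ balls of radius $\bfb_n/(4R_0)\le1$. On each ball, at most $\bfm_1\cdots\bfm_{n-1}$ branches of $f^{-(n-1)}$ follow the itinerary. By Lemma \ref{branch}, the branch sending $z_n$ to $z_1$ is univalent on $B(z_n,3)$. By Koebe's theorem and \eqref{prod}, it maps a covering ball containing $z_n$ to a set of diameter at most $C8^n\Theta^9Q\bfb_n$.

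Hence the points of $X_R$ with this itinerary have $\cH^t_\infty$-content at most
\begin{align*}
C^n\Theta^{26}(Q\bfb_n)^t\,\bfm_1\cdots\bfm_{n-1}
&\le C^ne^{s\bfx_1}\Theta^{28}Q^{t-s}\,W_s(j_1,\dots,j_n)\\
&\le C(j_1)\,C^nQ^\eps\,W_s(j_1,\dots,j_n).
\end{align*}
Here we used \eqref{W} and $\bfm_n^{s-1}\le\Theta^2$. By \eqref{q}, the factor $C^nQ^\eps$ is bounded once $R$ is large. Sum over the words of length $n$ with a given first letter $j_1$, and let $n\to\infty$. Since $Z_N(s)<\infty$, we get $\cH^t_\infty(X_R\cap U_{j_1})=0$. This completes the proof of Theorem \ref{series}. \qed

\begin{cor}\label{single}
Let $f\in\cB$ satisfy \eqref{growth}, with $\infty$ not an asymptotic value. Suppose that $M<\infty$, or that $|b_j|\le|a_j|^{1-\eta}$ for some $\eta>0$ and all large $j$. Then $\HD(\cI(f))=\delta^*$ is the critical exponent of \eqref{MUseries}, where $1/M=0$ if $M=\infty$.
\end{cor}

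\begin{proof}
Let $M<\infty$. For large $N$, each factor of $W_t$ is at most $M$ times the corresponding term of \eqref{MUseries}. So if \eqref{MUseries} converges, then $Z_N(t)$ is dominated by a convergent geometric series for large $N$. If \eqref{MUseries} diverges, then so does the part of $Z_N(t)$ coming from the words $(k,j)$ with $k$ fixed and $m_k=M$.

Let $M=\infty$. Then $\beta_j\le|a_j|^{-\eta}$, so $m_j=\beta_j^{-o(1)}$ and $\beta_j^{1/(\eta m_k)}\le|a_j|^{-1/m_k}\le1$. The same two arguments apply with an arbitrarily small change of $t$, if $m_k$ is chosen large.
\end{proof}

\section{Examples}\label{s7}

\subsection{Equal pole data and different dimensions}
We prove Theorem \ref{sharp}. As in \cite{BK,MU}, the examples are sums of rational functions, each small away from its pole. Put
$$
a_j=2^j,\qquad m_j=\lceil j^{1+2\gamma}\rceil,\qquad\eta_j=j^{-\gamma},\qquad b_j=\eta_ja_j/16 .
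$$
For $\kappa\in\{0,1\}$ and a large $j_0$, define
$$
f_\kappa=\sum_{j\ge j_0}T_j^{m_j},\qquad T_j(z)=\frac{b_j}{z-a_j}+\kappa(1-\eta_j).
$$
Off $V_j=\D(a_j,a_j/8)$ we have $|T_j|\le1-\eta_j/2$, so $|T_j|^{m_j}\le\exp(-j^{1+\gamma}/2)$. Hence $f_\kappa$ is meromorphic with the stated pole data, and $|f_\kappa|\le1$ off $\bigcup V_j$. In particular, all asymptotic values have modulus at most $1$.

The function $h_j=f_\kappa-T_j^{m_j}$ is bounded by $1$ on $\D(a_j,a_j/4)$, so $|h_j'|\le8/a_j$ on $V_j$. At a point of $V_j$ where $2\le|f_\kappa|<\infty$ we have $|T_j|\ge1$, and thus $|(T_j^{m_j})'|\ge4m_j\eta_j/a_j\ge16/a_j$. At such points, therefore,
\begin{equation}\label{compare}
|f_\kappa|\asymp|T_j|^{m_j},\qquad|f_\kappa'|\asymp|(T_j^{m_j})'|\ne0 .
\end{equation}
So $f_\kappa\in\cB$, and it remains to compute $\Delta(f_\kappa)$.

\smallskip
\emph{The function $f_1$.} On $E_j=\D(a_j+a_j/32,a_j/128)$ we have $\Re T_j\ge1+3\eta_j/5$, so $\log|f_1|\ge cj^{1+\gamma}$. Let $u$ be the indicator function of $\bigcup_{j\ge N}E_j$, with $N$ large. If $u(z)=1$, then $A(f_1(z))$ contains some $E_k$ with $k\ge N$, so $\bar u(f_1(z))\ge c$. By Lemma \ref{branch}(1), for any given $t<2$ we have $u\le\cK_tu$ for all large $N$. Thus $\Delta(f_1)=2$.

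\smallskip
\emph{The function $f_0$.} For $z\in V_j\cap\Om_2$ we have $|z-a_j|\le b_j$ and, by \eqref{compare},
\begin{equation}\label{ell0}
\ell(z)\asymp\frac{\eta_j}{m_j}\,|f_0(z)|^{-1/m_j}.
\end{equation}
Let $0<t<2/(1+\gamma)$. Put $E_j=\{b_j/4<|z-a_j|<b_j/2\}$ and $u=\sum_{j\ge N}\eta_j^{t-2}\mathbf 1_{E_j}$. Since $\diam E_j\asymp\eta_j$, we have $\|u\|_t<\infty$. For $z\in E_j$ the annulus $A(f_0(z))$ contains some $E_k$ with $k\asymp m_j$. So for large $N$ and $j\ge N$,
$$
\cK_tu(z)\ge c\,(m_j/\eta_j)^{2-t}m_j^{-\gamma t}=c\,m_j^{2-t-\gamma t}u(z)\ge u(z).
$$
Thus $\Delta(f_0)\ge2/(1+\gamma)$.

Conversely, let $2/(1+\gamma)<t<2$, and let $u$ be a $t$-subsolution on $\Om_R$. Put $\mu_j=\int_{V_j}u\,d\sigma$. Then $H=\sup_j\mu_j\eta_j^{-t}$ is positive and finite, because $0<\|u\|_t<\infty$. Each large value is taken $m_j$ times in $V_j$. By \eqref{change}, \eqref{ell0} and \eqref{fubini}, and since $\gamma t<1$,
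$$
\mu_j\eta_j^{-t}\le Cm_j^{1-t}\sum_k\mu_k2^{-kt/m_j}
\le CHm_j^{1-t}\sum_kk^{-\gamma t}2^{-kt/m_j}\le CHm_j^{2-t-\gamma t}.
$$
If $R$ is large, then $\mu_j>0$ only for large $j$, and we get the contradiction $H\le H/2$. So $\Delta(f_0)=2/(1+\gamma)$. \qed

\subsection{Quasiconformally equivalent entire functions}
We prove Theorem \ref{qc}, assuming as we may that $1<\theta<2$. Let $\Gamma$ be the clockwise boundary of the half-strip $\{\Re z>0,\ |\Im z|<\pi\}$. Outside the closed half-strip, $F$ is given by
$$
F(z)=\frac1{2\pi i}\int_\Gamma\frac{\exp(e^\zeta)}{\zeta-z}\,d\zeta .
$$
It continues to an entire function in $\cB$ with $\HD(\cI(F))=1$; see \cite{RS}. We shall deform its tract into a thin neighborhood of a snowflake curve.

By the residue theorem, $|F(z)|=|\exp(e^z)|+O(1)$ for $\Re z\ge1$ and $|\Im z|\le1$. Since $\int_\Gamma\exp(e^\zeta)d\zeta=2\pi i$, expanding the kernel gives $F(z)=-1/z+O(|z|^{-2})$ for $|\Im z|\ge4$. Let $H=\{|\Im z|>y_0\}$ with $y_0$ large. Then $-1/F=z+O(1)$ on $H$, and its derivative is within $1/2$ of $1$ by Cauchy's estimate. So $-1/F$ is injective on each of the two half-planes of $H$, and their images are disjoint. Thus $F$ is injective on $H$.

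There is a quasiconformal $\Phi:\C\to\C$ with
$$
|\Phi(x)-\Phi(y)|\asymp|x-y|^{1/\theta}\quad\text{for }x,y\in\R .
$$
Indeed, the natural parametrization of an unbounded von Koch curve of dimension $\theta$ has this property, and quasisymmetric embeddings of $\R$ extend quasiconformally to the plane \cite{Tu}.

Let $\psi$ have the Beltrami coefficient of $\Phi\circ(F|_H)^{-1}$ on $F(H)$, and coefficient $0$ elsewhere. Let $\varphi$ have the Beltrami coefficient of $\psi\circ F$. We take both to be quasiconformal homeomorphisms of $\C$ fixing $0$. Then $g=\psi\circ F\circ\varphi^{-1}$ is an entire function in $\cB$. Moreover, $\varphi$ and $\Phi$ have the same Beltrami coefficient on $H$.

Fix $t\in(1,\theta)$ and put $L(x,r)=|\varphi(x+r)-\varphi(x)|$. We claim that
\begin{equation}\label{snow}
L(x,r')\le C(r'/r)^{1/t}L(x,r)\quad\text{for }x\in\R,\ 1\le r\le r' .
\end{equation}
Take any $x_n\in\R$ and $r_n\to\infty$. Normalize $\varphi(x_n+r_nz)$ and $\Phi(x_n+r_nz)$ by affine maps so that they fix $0$ and $1$. Along a subsequence they converge to quasiconformal maps $\varphi_\infty$ and $\Phi_\infty$. The map $\varphi_\infty\circ\Phi_\infty^{-1}$ is conformal off the null set $\Phi_\infty(\R)$, so it is the identity. Hence
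$$
\limsup_{r\to\infty}\ \sup_{x\in\R}\frac{L(x,\Lambda r)}{L(x,r)}\le C_0\Lambda^{1/\theta}\quad\text{for every }\Lambda>1,
$$
with $C_0$ independent of $\Lambda$. Choose $\Lambda$ with $C_0\Lambda^{1/\theta}<\Lambda^{1/t}$ and iterate. Quasisymmetry of $\varphi$ takes care of bounded ranges of scales, and \eqref{snow} follows.

For large $N$ put
$$
E_n=\varphi(\D(n,1/4)),\qquad u=\sum_{n\ge N}\frac{\mathbf 1_{E_n}}{n\,\sigma(E_n)} .
$$
By quasisymmetry $|\varphi|\asymp L(n,n)$ on $\D(n,1/4)$. Quasisymmetry and \eqref{snow} then give
$$
\sigma(E_n)\ge cn^{-2/t},\qquad d(E_n,E_k)\ge c\min\Big\{1,\Big(\frac{k-n}n\Big)^{1/t}\Big\}\quad\text{for }k>n .
$$
Let $B$ be a ball of small radius $r$. If $B$ meets only one set $E_n$, then $\int_Bu\,d\sigma\le n^{-1}\min\{1,Cr^2n^{2/t}\}\le Cr^t$. If it meets several, with least index $n$ and greatest index $k$, then $\int_Bu\,d\sigma\le2(k-n)/n\le Cr^t$. So $\|u\|_t<\infty$.

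If $|w|\ge|\varphi(2N)|$, then $|w|=|\varphi(x)|$ for some real $x\ge2N$. By quasisymmetry $A(w)\supset\varphi(\D(x,cx))$, so $\bar u(w)\ge c$. Near infinity, $|\varphi|$ and $|\psi|$ lie between two positive powers of $|z|$. So on $E_n$ with $n\ge N$ we have $\log|g|\ge ce^n>\log|\varphi(2N)|$, and $\|g'\|\ge ce^n$ by Lemma \ref{branch}(1). For the operator $\cK_t$ of $g$ and all large $N$, this gives
$$
\cK_tu\ge ce^{(2-t)n}\ge Cn\ge u\quad\text{on }E_n .
$$
Thus $\Delta(g)\ge t$ for every $t<\theta$, and Theorem \ref{main} applies. \qed

\subsection{An example outside class $\cB$}\label{s73}
We prove Theorem \ref{notB}, now using the Euclidean metric. Avila and Lyubich \cite{AL2} constructed a Feigenbaum polynomial $p(\xi)=\xi^2+c_*$ whose Julia set has positive area and hyperbolic dimension less than $2$. By \cite{AL1}, its Poincar\'e exponent equals its hyperbolic dimension. So for some $t_0\in(1,2)$ the series
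\begin{equation}\label{poincare}
\sum_{n\ge0}\ \sum_{p^n(\xi)=\eta}|(p^n)'(\xi)|^{-t_0}
\end{equation}
converges, and is locally bounded in $\eta$, off the Julia set. The parameter $c_*$ lies on the boundary of the Mandelbrot set. We place copies of $p$ near a sequence tending to infinity.

\smallskip
\emph{Construction.} Let $a_j=j!$ and $|c_j|\le3$. (The $a_j$ are not poles here.) For a large $j_0$ put
$$
f(z)=\sum_{j\ge j_0}\frac{a_j-c_j/a_j}{1+(z-a_j)^2},\qquad V_j=\D(a_j,\sqrt{a_j}).
$$
Then $f$ is bounded off $\bigcup V_j$, so it takes every large value exactly twice in each $V_j$. On $\D(a_j,a_j/2)$, the sum $h_j$ of all terms other than the $j$th is $O(1/(ja_j))$. In the coordinate $\xi=-a_j(z-a_j)$ on this disk, $f$ therefore becomes
$$
p_j(\xi)=\frac{\xi^2+c_j}{1+\xi^2/a_j^2}+O(1/j),
$$
where the error term does not depend on $c_j$. In particular, $f:V_j\cap f^{-1}(V_j)\to V_j$ is quadratic-like. From now on $p_j$ denotes this restriction.

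We use the theory of Douady and Hubbard \cite[Chapters I, II and IV]{DH}. Fix the $c_i$ with $i\ne j$. The family $p_j$, $|c_j|<3$, has compact connectedness locus, and the critical value winds once around the critical point as $c_j$ goes around this locus. So straightening maps the locus homeomorphically onto the Mandelbrot set. Thus exactly one value of $c_j$ makes $p_j$ hybrid equivalent to $p$.

This value depends continuously on $(c_i)_{i\ne j}$ in the product topology. Indeed, a limit of such maps is quasiconformally conjugate to $p$, and hence hybrid equivalent to it, because boundary points of the Mandelbrot set are quasiconformally rigid. By the Schauder--Tychonoff fixed point theorem, we can choose $(c_j)$ so that all $p_j$ are hybrid equivalent to $p$. Their Julia sets have positive area, are forward invariant, lie in $\mathcal J(f)$ and tend to infinity. This proves the assertion about area.

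\smallskip
\emph{Orbits inside one disk.} Fix $t\in(t_0,2)$. Let $\Pi_j(\eta)$ be the series \eqref{poincare} with $p_j$ and $t$ in place of $p$ and $t_0$. We claim that $\Pi_j(\eta)\le C$ for all large $j$ and $10\le|\eta|<a_j^{3/2}$.

Since $p_j(\xi)-\xi^2-c_j\to0$ locally uniformly, the conjugacies between $p_j$ and $p$ can be chosen to hold on $\D(0,1000)$ and to tend to the identity, with dilatations tending to $1$. For large $j$, they and their inverses are then uniformly H\"older there with exponent $t_0/t$. By Koebe's theorem, the terms of both series are comparable to the corresponding powers of the diameters of the pullbacks of $\D(\eta,1)$, or of $\D(\eta,2)$. This proves the claim for $10\le|\eta|\le200$. If $|\eta|>200$, the two preimages $\xi$ of $\eta$ satisfy $10\le|\xi|\le|\eta|/2$ and $|p_j'(\xi)|\ge10$. So $\Pi_j(\eta)\le1+\frac15\max_\xi\Pi_j(\xi)$, and the claim follows by induction.

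\smallskip
\emph{Passing between disks.} Let $i,j\ge N$ be distinct, with $N$ large. Suppose that $z=a_j+\zeta\in V_j$ and $f(z)\in V_i':=\D(a_i,2\sqrt{a_i})$. Then $|1+\zeta^2|\asymp a_j/a_i$, which is either very small or very large. Hence $|\zeta|\asymp\max\{1,\sqrt{a_j/a_i}\}$. Since $h_j'=O(a_j^{-2})$ on $V_j$,
$$
|f'(z)|\asymp|\zeta|\,a_i^2/a_j\ge c\,a_i\sqrt{a_i/a_j}\,.
$$
So there are exactly two branches $V_i'\to V_j$ of $f^{-1}$. If every $V_k$ is rescaled to the unit disk, their derivatives are at most $C/a_i$. Their images lie in $\{|\xi|>10\}$, which misses the postcritical set of $p_j$.

Compose these two branches with all inverse branches of the iterates of $p_j$. By the claim and Koebe's theorem, the resulting rescaled maps $V_i\to V_j$ have Lipschitz constants whose $t$th powers add up to at most $Ca_i^{-t}$. Take $N$ with $\sum_{i\ge N}Ca_i^{-t}\le1/2$.

Consider the points of $V_j$ whose orbits stay in $\bigcup_{i\ge N}V_i$ and change disk infinitely often. They are covered by the images of the $k$-fold compositions of these maps. So their $t$-dimensional content is at most $C(j)2^{-k}$ for every $k$, and hence zero. Every escaping orbit contains such a point. Therefore $\HD(\cI(f))\le t<2$. \qed

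\end{document}
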